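\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Om}{\overline{\Omega}}

\title[The fundamental gap under nonnegative curvature]{Validity and failure of the fundamental gap estimate on manifolds with nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

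\begin{document}

\begin{abstract}
We determine the dimensions in which the fundamental gap $\lambda_2-\lambda_1$ of a convex domain of diameter $D$, in a manifold with $\Sec\ge0$, is bounded below by a uniform multiple of $D^{-2}$. In the first part we prove that such a bound holds on all surfaces, with an absolute constant and with no condition on the derivatives of the curvature. In the second part we show that it fails in every dimension $n\ge3$. There are metrics on $\Sp^n$ with $\Sec\ge1-\eps$, uniformly close to the round one, and geodesically convex domains for which $(\lambda_2-\lambda_1)D^2$ is exponentially small in the ratio of diameter to inradius. No faster decay is possible. The metrics are obtained by grafting spikes onto convex hypersurfaces. Sharp spikes also show that, on positively curved surfaces, the first eigenfunction need not be log-concave and the Euclidean constant $3\pi^2$ cannot be replaced by anything larger than $\pi^2$.
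\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many spectral estimates for convex sets in Euclidean space extend to curved spaces under a lower curvature bound. This is so for the first Dirichlet eigenvalue and for the first nonzero Neumann eigenvalue. The difference between the first two Dirichlet eigenvalues is harder to handle, because the standard estimates for it depend on second derivatives of the ground state.

Let $(M,g)$ be an $n$-dimensional Riemannian manifold. By a \emph{convex domain} we mean a connected, relatively compact open set $\Omega\subset M$ whose boundary is smooth, nonempty, and has nonnegative second fundamental form. We call $\Omega$ \emph{geodesically convex} if, in addition, that form is positive definite and every minimizing geodesic of $M$ with endpoints in $\Om$ lies in $\Om$. Our estimates hold for the larger class, and our counterexamples belong to the smaller one. Let $\lambda_1<\lambda_2$ be the first two Dirichlet eigenvalues of $-\Delta$ on $\Omega$, and let $D$ be its diameter. We study the following question.

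\begin{problem}\label{pb}
Let $n\ge2$. Is there a constant $c_n>0$ such that
\begin{equation}\label{gap}
\lambda_2-\lambda_1\ \ge\ \frac{c_n}{D^2}
\end{equation}
for every convex domain in every $n$-manifold with $\Sec\ge0$? Can one take $c_n=3\pi^2$?
\end{problem}

\noindent\textbf{Notation.} We write $\Gamma=\lambda_2-\lambda_1$. Distances $|xy|$, balls $B_R(x)$ and the diameter refer to the length metric of $\Om$. We set $d=\dist(\cdot,\partial\Omega)$, and $r=\max d$ is the inradius. The first eigenfunction is $u>0$ and a second one is $v$, both with unit $L^2$ norm. The Gauss curvature of a surface is $K$. For $F:\R^n\to\R$ we denote by $g_F=|dz|^2+dF^2$ the metric of its graph. Euclidean derivatives are written $\partial$, and covariant ones $\nabla$.

\medskip

In $\R^n$, Singer, Wong, Yau and Yau \cite{SWYY} proved \eqref{gap} with the constant $\pi^2/4$, and Yu and Zhong \cite{YZ} improved it to $\pi^2$. The sharp value $3\pi^2$, conjectured by van den Berg \cite{vdB} among others, was obtained by Andrews and Clutterbuck \cite{AC}. Later work treated the round sphere and negative curvature.

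\begin{theorem}[see \cite{AC,SWW,HWZ,DSW} for (i) and \cite{BCNSWW,KN} for (ii)]\label{known}
\
\begin{itemize}
\item[(i)] Convex domains in $\R^n$ and in the round sphere $\Sp^n$ satisfy $\Gamma D^2\ge3\pi^2$.
\item[(ii)] If $M$ has a tangent plane of negative sectional curvature, then it contains convex sets with $\Gamma D^2$ arbitrarily small.
\end{itemize}
\end{theorem}

By (ii), the hypothesis $\Sec\ge0$ in Problem \ref{pb} is necessary. The sufficient conditions that we know of involve derivatives of the metric beyond the curvature. Khan, Nguyen, Tuerkoen and Wei \cite{KNTW} treat positively curved surfaces whose curvature satisfies a second order differential inequality; see also \cite{KTW}. Khan and Tuerkoen \cite{KT} treat conformally flat metrics under conditions on the conformal factor and on the domain. Aryan and Law \cite{AL} prove concavity theorems on locally symmetric spaces with $\Sec\ge0$. The general bound of Oden, Sung and Wang \cite{OSW} depends on an interior rolling ball condition. To the best of our knowledge, Problem \ref{pb} has remained open in every dimension.

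\medskip

The first part of the paper answers the first question affirmatively for surfaces.

\begin{theorem}\label{surf}
There is an absolute constant $c>0$ such that every convex domain in a surface with $K\ge0$ satisfies
\[
\lambda_2-\lambda_1\ \ge\ c\Big(\lambda_2-\frac{\pi^2}{4r^2}\Big)\ \ge\ \frac{c^2}{D^2}.
\]
\end{theorem}

\begin{remark}
The inequality $\lambda_1\ge\pi^2/(4r^2)$ is classical \cite{Hersch,Kasue}. Hence Theorem \ref{surf} determines the gap up to a constant factor: it is comparable to $\lambda_2-\pi^2/(4r^2)$.
\end{remark}

The usual proof of \eqref{gap} has two steps:
\begin{enumerate}
\item the function $\log u$ is concave, by \cite{BL} or by a maximum principle;
\item $\Gamma$ is the Neumann gap of the measure $u^2\,d\mathrm{vol}$, and log-concave measures satisfy a Poincar\'e inequality.
\end{enumerate}
Theorem \ref{sharp} below shows that step (1) is false when one only assumes $K\ge0$. We work instead with the concave function $\sin(\pi d/2r)$, which is a supersolution. It confines the first two eigenfunctions to a tube around a geodesic. A test function on that tube then shows that $u$ varies by a bounded factor along the middle part of the geodesic. The reduction of a thin convex domain to one dimension, at a length scale dictated by its width, follows Jerison's work in the plane \cite{Jerison}. Domains that are not thin are covered by an elementary bound, valid in all dimensions and in the spirit of \cite{OSW}.

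\begin{proposition}\label{general}
Every convex domain in an $n$-manifold with $\Sec\ge0$ satisfies $\Gamma D^2\ge\exp(-C_nD/r)$.
\end{proposition}

In the second part we show that, from dimension three on, Proposition \ref{general} is optimal up to the constant in the exponent. In particular the answer to Problem \ref{pb} is negative.

\begin{theorem}\label{high}
Let $n\ge3$ and $\eps\in(0,1)$, and let $g_0$ be the round metric of $\Sp^n$. There exist $c>0$, smooth metrics $g_j$ on $\Sp^n$ and geodesically convex domains $\Omega_j\subset(\Sp^n,g_j)$ such that
\[
\Sec_{g_j}\ge1-\eps,\qquad(1-\eps)g_0\le g_j\le(1+\eps)g_0,
\]
and
\[
\frac{D_j}{r_j}\to\infty,\qquad\Gamma(\Omega_j)\,D_j^2\le\exp\Big(-c\,\frac{D_j}{r_j}\Big).
\]
The metrics $g_j$ are induced by strictly convex hypersurfaces of $\R^{n+1}$, and they equal $g_0$ outside a ball of radius $\eps$.
\end{theorem}

The construction is local, so it can be repeated within a single manifold.

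\begin{corollary}\label{single}
For every $n\ge3$ there is a complete metric on $\R^n$ with $\Sec>0$ for which the infimum of $\Gamma D^2$ over geodesically convex domains is zero.
\end{corollary}

Our last result concerns surfaces again. Part (i) answers the second question of Problem \ref{pb} for $n=2$. Part (ii) shows that the log-concavity theorem of \cite{KNTW} needs some hypothesis beyond positive curvature.

\begin{theorem}\label{sharp}
Let $\eps\in(0,1)$.
\begin{itemize}
\item[(i)] There are a smooth metric on $\Sp^2$ with $K\ge1$ and a geodesically convex domain with $\Gamma D^2\le\pi^2+\eps$.
\item[(ii)] Let $\Omega$ be a ball of radius less than $\pi/2$ in the round $\Sp^2$. There is a smooth metric with $K\ge1-\eps$, round outside a compact subset of $\Omega$, such that $\Omega$ is geodesically convex and every round ball of radius $\eps$ in $\Omega$ contains a point where $\nabla^2\log u$ has an eigenvalue larger than $1/\eps$.
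\end{itemize}
\end{theorem}

The method of the second part comes from the work of Honda, Mari, Rimoldi and Veronelli \cite{HMRV} on the density of $C^\infty_c$ in $W^{2,p}$; see also \cite{OS,MV}. They add spikes of small slope to a strictly convex graph. This preserves the lower curvature bound, however finely the tips are rounded. Building on De Philippis and N\'u\~nez-Zimbr\'on \cite{DPNZ}, they show that a function with controlled Hessian must have an almost vanishing gradient at the tips. They then place infinitely many such modifications in one complete manifold.

Theorem \ref{sharp}(ii) applies this mechanism to $\log u$. In Theorem \ref{sharp}(i), two sharp points at the ends of a thin domain force the longitudinal derivative of the eigenfunctions to vanish there. The limiting one-dimensional problem then has Neumann conditions, whose gap is $\pi^2/D^2$.

For Theorem \ref{high} we stretch a spike into a long ridge and let its profile change slowly along the ridge. The domain is a tube around the ridge, and the first eigenvalue of its cross-sections acts as a potential. When the cross-sections have dimension at least two, one can make this potential larger in the middle than near the ends without losing the convexity of the graph. This gives a double well. Double wells also underlie the examples of \cite{BCNSWW,KN}, where they come from a neck that requires negative curvature.

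\medskip

Several questions remain.
\begin{itemize}
\item[-] The optimal constant $c_2$ lies in $(0,\pi^2]$. Is it equal to $\pi^2$?
\item[-] The curvature of the metrics in Theorem \ref{high} is unbounded above. Does \eqref{gap} hold when $0<a\le\Sec\le b$, with a constant depending on $n$ and $b/a$?
\item[-] Does \eqref{gap} hold on Einstein manifolds with $\Sec\ge0$?
\end{itemize}

\section{The gap estimate when $n=2$}

\subsection{Estimates in all dimensions}

Let $\Omega$ be a convex domain in an $n$-manifold with $\Sec\ge0$. In this section $C$ and $c$ denote positive constants depending only on $n$. Set
\[
X_\sigma=\{d\ge r-\sigma\},\qquad\Phi=\sin\frac{\pi d}{2r},\qquad\mathcal E=\operatorname{span}\{u,v\}.
\]
Every $w\in\mathcal E$ satisfies $\int|\nabla w|^2\le\lambda_2\int w^2$. For Lipschitz $\psi$ vanishing on $\partial\Omega$, integration by parts gives
\begin{equation}\label{picone}
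\int u^2\Big|\nabla\frac\psi u\Big|^2=\int\big(|\nabla\psi|^2-\lambda_1\psi^2\big),\qquad\text{and in particular}\qquad\int u^2\Big|\nabla\frac vu\Big|^2=\Gamma .
\end{equation}

We use three standard facts.

(a) The space $\Om$ has nonnegative curvature in the sense of Alexandrov. Its shortest paths are geodesics, and Toponogov's theorem holds in it. The function $d$ is concave along geodesics \cite{CG}. Hence $\Phi$ is concave, and $X_\sigma$ contains every geodesic joining two of its points.

(b) Let $\m$ be the volume measure on $X_\sigma$ with $\sigma>0$, or the measure $\Phi^2d\mathrm{vol}$ on $\Om$. By (a), these spaces are $CD(0,n+2)$ \cite{Sturm}. They are geodesic, doubling, and satisfy a weak Poincar\'e inequality \cite{Rajala}. By \cite[Section 9]{HK}, each of their balls $B$ of radius $R$ satisfies
\begin{equation}\label{poinc}
\int_B|f-f_B|^2\,d\m\le CR^2\int_B|\nabla f|^2\,d\m ,
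\end{equation}
where $f_B$ is the $\m$-mean of $f$ on $B$.

(c) The domain contains two disjoint balls of radius $r/4$. Cheng's comparison theorem \cite{Cheng} and the Cheng--Yau estimate \cite{CY}, applied to the harmonic function $e^{\sqrt{\lambda_1}t}u$ on $\Omega\times\R$, give
\begin{equation}\label{cy}
\lambda_2\le\frac C{r^2},\qquad|\nabla\log u|\le\frac Cd .
\end{equation}

Almost every $x\in\Omega$ lies on a unique maximal segment that starts on $\partial\Omega$ and minimizes the distance to $\partial\Omega$. Let $T(x)\le r$ be the length of this segment. The next lemma is the classical argument for the inradius bound \cite{Hersch,Kasue}, with the remainders kept.

\begin{lemma}\label{normal}
If $w\in C^\infty(\Om)$ vanishes on $\partial\Omega$ and $\delta>0$, then
\begin{gather}
\int\frac{\pi^2}{4T^2}\,w^2\le\int|\nabla w|^2,\qquad\int_{\{d<\delta\}}w^2\le\frac{4\delta^2}{\pi^2}\int|\nabla w|^2,\label{hersch}\\
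\int\Phi^2\Big|\nabla\frac w\Phi\Big|^2\le\int\Big(|\nabla w|^2-\frac{\pi^2}{4r^2}w^2\Big).\label{ground}
\end{gather}
\end{lemma}

\begin{proof}
The Jacobian of the normal exponential map is nonincreasing along each segment. It is therefore a positive superposition of indicator functions of intervals $[0,t]$. On such an interval $\int_0^t(w')^2\ge(\pi/2t)^2\int_0^tw^2$. Applying this on $[0,T]$ and on $[0,\min(T,\delta)]$ gives \eqref{hersch}.

Since $\Delta d\le0$ weakly, we have $-\Delta\Phi\ge(\pi/2r)^2\Phi$ weakly. Test this with the Lipschitz function $w^2/\Phi$. The identity $\Phi^2|\nabla(w/\Phi)|^2=|\nabla w|^2-\langle\nabla\Phi,\nabla(w^2/\Phi)\rangle$ then gives \eqref{ground}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{general}]
Scale so that $r=1$; then $D\ge1$. By \eqref{cy} and \eqref{hersch} there is $\delta=\delta(n)\in(0,1)$ such that every $w\in\mathcal E$ has at least half of its $L^2$ mass in $X=\{d\ge\delta\}$. By (a) and \eqref{cy}, $\sup_Xu\le e^{CD}\inf_Xu$. Let $f=v/u$, and let $\bar f$ be its mean on $X$. The function $v-\bar fu$ has $L^2$ norm at least $1$. By \eqref{poinc} and \eqref{picone},
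\[
\frac12\le\int_Xu^2(f-\bar f)^2\le CD^2\sup_Xu^2\int_X|\nabla f|^2\le CD^2e^{2CD}\,\Gamma .\qedhere
\]
\end{proof}

\subsection{The tube lemmas}

Now let $n=2$, assume that $\Om$ is a disc, and scale so that $r=\pi/2$. Fix $\sigma\in[0,1/20]$ and a unit speed minimizing geodesic $\gamma:[0,\ell]\to X_\sigma$ with $\ell\ge100$. Put
\[
p=\gamma(0),\qquad q=\gamma(\ell),\qquad b=\dist(p,\cdot),\qquad y=\dist(\gamma,\cdot),\qquad\rho=r-\sigma .
\]
Then $3/2<\rho<2$, and $y\ge\rho$ on $\partial\Omega$. Let $\mathcal J=|\nabla b\wedge\nabla y|$, so that $\mathcal J^2+\langle\nabla b,\nabla y\rangle^2=1$ almost everywhere.

If $\gamma(s)$ is a point of $\gamma$ nearest to $x$, then $|b(x)-s|\le y(x)$. If moreover $0<s<\ell$, the segment from $x$ meets $\gamma$ at a right angle, and Toponogov's theorem gives $|x\gamma(s')|^2\le(s-s')^2+y(x)^2$ for all $s'$. Taking $s'=0$ and $s'=\ell$, and using $b(x)\ge\ell-|xq|$, we get
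\begin{equation}\label{hinge}
|b(x)-s|\le\frac{y(x)^2}{2\min(s,\ell-s)} .
\end{equation}

\begin{lemma}\label{arcs}
Let $\tilde b\in C^\infty(\Om)$ satisfy $|\tilde b-b|<1/10$. For almost every $s\in(2,\ell-2)$, the set $\{\tilde b=s\}$ contains an arc that has both endpoints on $\partial\Omega$, meets $\gamma$, and separates $p$ from $q$.

Consequently, if $f\ge0$ is continuous and supported in $(2,\ell-2)$, and $G\ge0$ is a bounded Borel function, then
\begin{equation}\label{lower}
\int_{\{y<\rho\}}f(b)\,G(y)\,\mathcal J\ \ge\ 2\int f\int_0^\rho G .
\end{equation}
In particular, $B_{3/10}(\gamma(s))$ has area at least $1/25$ for every $s\in[3,\ell-3]$.
\end{lemma}

\begin{proof}
Extend $\gamma$ at both ends by shortest segments to $\partial\Omega$. They have length at most $r$, so $\tilde b<2$ on the first and $\tilde b>\ell-2$ on the second. Let $s$ be a regular value of $\tilde b$, of $\tilde b|_{\partial\Omega}$ and of $\tilde b\circ\gamma$. The level set consists of circles and of arcs ending on $\partial\Omega$. The extended path crosses it transversally an odd number of times, and only along $\gamma$. Each circle bounds a disc in $\Omega$, so it is crossed an even number of times. Hence some arc is crossed an odd number of times, and this arc separates $p$ from $q$.

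Along this arc, $y$ passes from a value at least $\rho$ to $0$, and back to a value at least $\rho$. The coarea formula therefore gives \eqref{lower} with $\tilde b$ in place of $b$. Now let $\tilde b\to b$ uniformly and in $W^{1,1}$.

Finally, $B_{3/10}(\gamma(s))$ contains $\{|b-s|<1/10,\ y<1/10\}$, which has area at least $1/25$ by \eqref{lower}.
\end{proof}

\begin{lemma}\label{test}
Let $\eps\in(0,1/10]$ and suppose that $\eps\ell\ge10$. There is a Lipschitz function $\psi$ vanishing on $\partial\Omega$ such that $1/2\le\psi\le1$ on $B_{1/2}(\gamma(s))$ for all $s\in[3\eps\ell,(1-3\eps)\ell]$, and
\[
\int\psi^2\ge\frac\ell2,\qquad\int\big(|\nabla\psi|^2-\psi^2\big)\le C\sigma\ell+\frac{C_\eps}\ell .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be the continuous function that vanishes outside $[\eps\ell,(1-\eps)\ell]$, equals $1$ on $[2\eps\ell,(1-2\eps)\ell]$, and is linear in between. Put $I=\int\chi^2$ and $k=\pi/(2\rho)$. Define
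\[
\psi=\chi(b)\cos(ky)\quad\text{on }\{y<\rho\},\qquad\psi=0\quad\text{elsewhere}.
\]
The pointwise bounds are immediate, and \eqref{lower} gives $\int\psi^2\ge\rho I\ge\ell/2$.

Let $N$ be the set where $y<\rho$ and $b\in\supp\chi$. Every point of $N$ has a nearest point $\gamma(s)$ with $\min(s,\ell-s)\ge\eps\ell/2$. Hence $N$ is covered by Fermi coordinates along $\gamma$, used up to the cut locus. Their Jacobian is at most $1$, because $K\ge0$. In particular $N$ has area at most $2\rho\ell$. By \eqref{hinge}, $|b-s|\le h:=4/(\eps\ell)$ on $N$. The function $s\mapsto\sup_{|s'-s|\le h}\chi(s')^2$ has integral $I+2h$. Therefore, for $G\ge0$,
\begin{equation}\label{upper}
\int_N\chi(b)^2G(y)\le2(I+2h)\int_0^\rho G .
\end{equation}
Subtracting \eqref{lower} from \eqref{upper}, with $G=1$ and $f=\chi^2$, we find
\[
\int_N\chi(b)^2\langle\nabla b,\nabla y\rangle^2\le2\int_N\chi(b)^2(1-\mathcal J)\le8\rho h .
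\]
Also $\int_N\chi'(b)^2\le2\rho/(\eps^2\ell)$. On $N$ we have
\[
|\nabla\psi|^2\le k^2\chi(b)^2\sin^2(ky)+(1+k)\chi'(b)^2+k\,\chi(b)^2\langle\nabla b,\nabla y\rangle^2 .
\]
Using \eqref{upper} for the first term, we get $\int|\nabla\psi|^2\le k^2\rho I+C_\eps/\ell$. Since $k^2-1\le C\sigma$ and $\int\psi^2\ge\rho I$, the lemma follows.
\end{proof}

\begin{lemma}\label{thin}
There is an absolute constant $R_1\ge100$ such that, if $\ell=\diam X_\sigma\ge R_1$, then $y\le R_1$ on $X_\sigma$.
\end{lemma}

\begin{proof}
We first claim that, for a large absolute constant $R_0\ge25$,
\begin{equation}\label{middle}
y(x)<8\quad\text{whenever $x\in\Om$ has a nearest point $\gamma(s)$ with $R_0\le s\le\ell-R_0$.}
\end{equation}
Suppose $y(x)\ge8$, and let $z$ be the point of the segment from $\gamma(s)$ to $x$ at distance $4$ from $\gamma(s)$. Let $e$ be the direction from $z$ to $\gamma(s)$. Let $e_\pm$ be directions of minimizing geodesics from $z$ to $\gamma(s\pm R_0)$. The two distances $|z\gamma(s\pm R_0)|$ are at most $(R_0^2+16)^{1/2}$ and their sum is at least $2R_0$, so both equal $R_0+O(1/R_0)$. By Toponogov's theorem, as $R_0\to\infty$,
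\[
\angle(e_+,e_-)\ge\pi-o(1),\qquad\angle(e_\pm,e)\ge\frac\pi2-o(1).
\]
Thus $e_+$ and $e_-$ are almost opposite and almost orthogonal to $e$. The tangent space is a plane, so one of $e,-e,e_+,e_-$ makes an angle less than $\pi/3$ with a shortest segment from $z$ to $\partial\Omega$. The geodesic in that direction remains in $\Om$ for a length at least $4$. Along it $d$ is concave, with initial slope at most $-1/2$. Hence $d(z)\ge2>r$, which is impossible. This proves \eqref{middle}.

Set $R_1=2R_0+50$ and let $x\in X_\sigma$. By \eqref{middle} and the symmetry between $p$ and $q$, we may assume that $x$ has a nearest point $\gamma(s)$ with $s<R_0$. Lemma \ref{arcs} provides $s_1\in[R_0+10,R_0+11]$ and an arc $\mathcal A$ that meets $\gamma$, separates $p$ from $q$, and on which $|b-s_1|<1/10$.

If a point of $\mathcal A$ has $y\le9$, its nearest points on $\gamma$ have parameters in $(s_1-10,s_1+10)$. Then \eqref{middle} gives $y<8$ there. Since $\mathcal A$ is connected and meets $\gamma$, this holds on all of $\mathcal A$. In particular $\mathcal A\subset B_{18}(\gamma(s_1))$, and no point of $\mathcal A$ has $\gamma(s)$ as a nearest point.

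It follows that the segment from $x$ to $\gamma(s)$ misses $\mathcal A$, and so does $\gamma|_{[0,s]}$. Hence $\mathcal A$ separates $x$ from $q$, and
\[
\ell\ge|xq|\ge\big(|x\gamma(s_1)|-18\big)+\big(\ell-s_1-18\big).
\]
Therefore $y(x)\le s_1+36\le R_1$.
\end{proof}

\subsection{Proof of Theorem \ref{surf}}

Scale so that $r=\pi/2$, and put $\mu=\lambda_1-1$. By \eqref{hersch} and \eqref{cy}, $0\le\mu\le C$. Choose $w\in\mathcal E\setminus\{0\}$ such that $w/\Phi$ has zero mean for $\Phi^2d\mathrm{vol}$. Then \eqref{ground} and \eqref{poinc} give $\lambda_2-1\ge c/D^2$. Since $\lambda_2-1=\Gamma+\mu$, it remains to prove
\begin{equation}\label{goal}
\Gamma\ge c\mu .
\end{equation}
We may assume $\Gamma\le\mu$, so that $\mu>0$ and $\lambda_2-1\le2\mu$. By the Gauss--Bonnet theorem, either $\Om$ is a disc, or it is flat with geodesic boundary. In the second case it is a quotient of a flat strip of width $2r$, and $\mu=0$. So $\Om$ is a disc.

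\medskip
\noindent\emph{Step 1: the length scale.} Let $\ell(\sigma)=\diam X_\sigma$. Lemma \ref{test} with $\eps=1/10$ gives $\mu\le C_1(\sigma+\ell(\sigma)^{-2})$ whenever $\sigma\le1/20$ and $\ell(\sigma)\ge100$. Take $\sigma_0=c_0\mu$, where the absolute constant $c_0\le1/(2C_1)$ is so small that $\sigma_0\le\min(\mu,1/20)$. Then $\ell(\sigma_0)\le C\mu^{-1/2}$.

Let $o$ be a maximum point of $d$, and let $x\in X_\sigma$ with $\sigma\ge\sigma_0$. By concavity, the initial fraction $\sigma_0/\sigma$ of a minimizing geodesic from $o$ to $x$ lies in $X_{\sigma_0}$. Hence
\begin{equation}\label{length}
\ell(\sigma)\le2\frac{\sigma}{\sigma_0}\,\ell(\sigma_0)\le C\sigma\mu^{-3/2}\qquad\text{for }\sigma_0\le\sigma\le r .
\end{equation}
In particular $D\le C\mu^{-3/2}$. For any fixed $\mu_0>0$, Proposition \ref{general} therefore gives \eqref{goal} when $\mu\ge\mu_0$.

From now on $\mu<\mu_0\le1/80$. We shall choose first $\eps$ and then $\mu_0$ as absolute constants. Set $\sigma=4\mu$ and $\ell=\ell(\sigma)$. By \eqref{length},
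\begin{equation}\label{lmu}
\mu\ell^2\le C .
\end{equation}

\medskip
\noindent\emph{Step 2: localization.} Let $w\in\mathcal E$ have unit norm. By Lemma \ref{normal},
\begin{equation}\label{two}
\int\Big(\frac{r^2}{T^2}-1\Big)w^2\le2\mu,\qquad\int\Phi^2\Big|\nabla\frac w\Phi\Big|^2\le2\mu .
\end{equation}
Where $T\le r-\sigma$ we have $r^2/T^2-1\ge\sigma$. Where $T>r-\sigma$, the normal segment reaches $X_\sigma$. Hence
\begin{equation}\label{half}
\int_{\{\dist(\cdot,X_\sigma)\le r\}}w^2\ge\frac12 .
\end{equation}
This set lies in $B_{\ell+2}(o)$. Choose $w$ so that $w/\Phi$ has zero mean on that ball for $\Phi^2d\mathrm{vol}$. Then \eqref{poinc} and \eqref{two} give $1/2\le C(\ell+2)^2\mu$. For $\mu_0$ small we therefore have $\ell\ge\max(R_1,10/\eps)$.

Let $\gamma$ be a geodesic realizing the diameter of $X_\sigma$, and let $z_j=\gamma(j/10)$ for the integers $0\le j\le10\ell$. We use two chains of balls:
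\[
B_j=B_{R_1+3}(z_j)\quad\text{for all }j,\qquad B_j'=B_{1/2}(z_j)\quad\text{for }j\in\mathcal I=\{j:\ 3\eps\ell\le j/10\le(1-3\eps)\ell\}.
\]
Put $Z=\bigcup_{j\in\mathcal I}B_j'$. On $Z$ we have $d\ge1$. By Lemma \ref{thin}, the balls $B_j$ cover the set in \eqref{half}.

Each chain has bounded overlap, because $\gamma$ is minimizing, and its balls have bounded area. By Lemma \ref{arcs}, two consecutive balls of either chain share a set of area at least $1/25$ on which $d\ge1$. Let $\m$ be $d\mathrm{vol}$ or $\Phi^2d\mathrm{vol}$, and let $f_j$ be the $\m$-mean of a function $f$ on $B_j$. Then \eqref{poinc} gives
\begin{equation}\label{chain}
\sum_j\int_{B_j}|f-f_j|^2\,d\m+\sum_j|f_{j+1}-f_j|^2\le C\int_{\bigcup_jB_j}|\nabla f|^2\,d\m .
\end{equation}
The same inequality holds for the chain $B_j'$.

\medskip
\noindent\emph{Step 3: the set $Z$ carries a fixed share of the mass.} Let $w\in\mathcal E$ have unit norm, and let $a_j$ be the mean of $w/\Phi$ on $B_j$ for $\Phi^2d\mathrm{vol}$. In this step the constants do not depend on $\eps$. By \eqref{chain}, \eqref{two} and Jensen's inequality,
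\[
\sum_j\int_{B_j}|w-a_j\Phi|^2+\sum_j|a_{j+1}-a_j|^2\le C\mu,\qquad\sum_ja_j^2\le C .
\]
Together with \eqref{lmu}, this yields
\[
\max_ja_j^2\le\frac C\ell\sum_ja_j^2+\sum_j|a_{j+1}^2-a_j^2|\le\frac C\ell+C\sqrt\mu\le\frac C\ell .
\]
At most $C\eps\ell$ indices lie outside $\mathcal I$. For $j\in\mathcal I$ we have $a_j^2\le C\int_{B_j'}w^2+C\int_{B_j}|w-a_j\Phi|^2$. By \eqref{half},
\[
\frac12\le\sum_j\int_{B_j}w^2\le C\sum_ja_j^2+C\mu\le C\int_Zw^2+C\eps+C\mu .
\]
Fix $\eps\le1/10$ with $C\eps\le1/8$, and require $C\mu_0\le1/8$. Then
\begin{equation}\label{obs}
\int_Zw^2\ge c\int_\Omega w^2\qquad\text{for all }w\in\mathcal E .
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.} Let $\psi$ be given by Lemma \ref{test}. By \eqref{picone}, the inequality $\lambda_1\ge1$, and \eqref{lmu},
\[
\frac14\int_Z\Big|\nabla\log\frac u\psi\Big|^2\le\int\big(|\nabla\psi|^2-\psi^2\big)\le C\mu\ell+\frac C\ell\le\frac C\ell .
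\]
There are at most $10\ell+1$ balls $B_j'$. By \eqref{chain} and the Cauchy--Schwarz inequality, the means of $\log(u/\psi)$ on any two of them differ by at most $C$. On each of them $1/2\le\psi\le1$, and $|\nabla\log u|\le C$ by \eqref{cy}. Hence
\[
\sup_Zu\le C\inf_Zu .
\]
Let $f=v/u$, and let $\bar f$ be its mean on one of the balls $B_j'$. By \eqref{chain}, $\int_Z(f-\bar f)^2\le C\ell^2\int_Z|\nabla f|^2$. Apply \eqref{obs} to $w=v-\bar fu$, whose norm is at least $1$:
\[
c\le\int_Zu^2(f-\bar f)^2\le C\ell^2\int_Zu^2|\nabla f|^2\le C\ell^2\,\Gamma .
\]
By \eqref{lmu} this proves \eqref{goal}, and with it the theorem. \qed

\section{Failure when $n\ge3$: a counterexample with curvature $\Sec>0$}

\subsection{Grafting spikes onto a convex hypersurface}

The next lemma is the device of \cite[Section 3.1]{HMRV}, with an arbitrary convex function of small slope in place of a conical spike.

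\begin{lemma}\label{graft}
Let $M\subset\R^{n+1}$ be a smooth hypersurface with positive principal curvatures and induced metric $g$. Let $V$ be a neighbourhood of a point $o\in M$, and let $\eps\in(0,1)$. There is $\alpha>0$ with the following property. For every smooth convex $\alpha$-Lipschitz function $F:\R^n\to\R$ with $F(0)=0$, there are immersions of $M$ in $\R^{n+1}$, indexed by $\tau>0$, whose induced metrics $g^\tau$ satisfy:
\begin{itemize}
\item[(i)] $g^\tau=g$ outside $V$, and $(1-\eps)g\le g^\tau\le(1+\eps)g$;
\item[(ii)] the least principal curvature at each point is at least $1-\eps$ times the original one;
\item[(iii)] in a fixed chart centred at $o$ we have $g^\tau\ge|dz|^2$, and the pull-back of $\tau^{-2}g^\tau$ by $z\mapsto\tau z$ converges to $g_F$ in $C^\infty_{\mathrm{loc}}(\R^n)$ as $\tau\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Near $o$, write $M$ as the graph over its tangent plane of a function $P$ with $P(0)=0$, $\partial P(0)=0$ and $\partial^2P>0$. Let $\zeta\ge0$ be a smooth function that equals $1$ near $0$ and is supported in a small ball corresponding to a subset of $V$. Put $F_\tau(z)=\tau F(z/\tau)$, and replace $P$ by $P_\tau=P+\zeta F_\tau$. We have $|F_\tau|\le\alpha|z|$, $|\partial F_\tau|\le\alpha$ and $\zeta\,\partial^2F_\tau\ge0$. Hence
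\[
|P_\tau-P|+|\partial P_\tau-\partial P|\le C\alpha,\qquad\partial^2P_\tau\ge\partial^2P-C\alpha|dz|^2,
\]
where $C$ depends only on $\zeta$. The new metric is $g_{P_\tau}$, and the new second fundamental form is $(1+|\partial P_\tau|^2)^{-1/2}\partial^2P_\tau$. This gives (i) and (ii) for small $\alpha$. Finally, $\tau^{-1}P_\tau(\tau z)\to F(z)$ smoothly on compact sets, which gives (iii).
\end{proof}

We shall graft the following block.

\begin{lemma}\label{block}
Let $n\ge3$ and $\alpha\in(0,1)$. There is $c>0$ such that, for all large $L$, there exist smooth convex functions $F,\phi:\R^n\to\R$ with the following properties. The function $F$ is $\alpha$-Lipschitz and $F(0)=0$. The set $\Omega=\{\phi<1\}$ is a bounded smooth domain. With respect to the metric $g_F$:
\begin{itemize}
\item[(P1)] $2L\le D\le6L$ and $1/2\le r\le2$;
\item[(P2)] $\nabla^2\phi>0$ at every point outside $\Omega$ whose Euclidean distance from $\Omega$ is at most $4L$;
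\item[(P3)] $\Gamma\le e^{-cL}$.
\end{itemize}
\end{lemma}

\subsection{Proof of Theorem \ref{high} and Corollary \ref{single}}

Take $M$, $V$, $\eps$ and $\alpha<1$ as in Lemma \ref{graft}. Fix a large $L$ and graft the function $F$ of Lemma \ref{block}. We work in the rescaled chart of Lemma \ref{graft}(iii), where $\Omega$ is a fixed set.

As $\tau\to0$, the metric converges smoothly to $g_F$ on compact sets. Hence $\lambda_1$, $\lambda_2$, $D$ and $r$ converge to their values for $g_F$, and (P2) persists for small $\tau$. In particular $\partial\Omega$ has positive definite second fundamental form.

For small $\tau$, a minimizing geodesic of $M$ with endpoints in $\Om$ has length at most $7L$. The metric dominates the Euclidean one, so this geodesic stays within Euclidean distance $4L$ of $\Omega$. If it left $\Om$, the restriction of $\phi$ to it would have an interior maximum larger than $1$, contradicting (P2). So $\Omega$ is geodesically convex.

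The quantities $\Gamma D^2$ and $D/r$ are scale invariant. For small $\tau$ they satisfy
\begin{equation}\label{final}
\Gamma D^2\le72L^2e^{-cL},\qquad\frac L2\le\frac Dr\le13L .
\end{equation}

For Theorem \ref{high}, take $M=\Sp^n$, take for $V$ a ball of radius $\eps$, and use Lemma \ref{graft} with $\eps/2$. By the Gauss equation, $\Sec\ge(1-\eps/2)^2\ge1-\eps$. Letting $L\to\infty$ in \eqref{final} gives the required sequence, after decreasing $c$.

For Corollary \ref{single}, let $M$ be a paraboloid and take a locally finite family of disjoint bounded open sets $V_j\subset M$. Perform the construction in each $V_j$ with $\eps=1/2$, choosing $L$ so large that $\Gamma D^2<1/j$. The resulting metric is smooth and has positive curvature. It is complete because it is bi-Lipschitz to the original one. The proof of geodesic convexity only uses the metric in $V_j$, so it is not affected by the other modifications. \qed

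\subsection{Proof of Lemma \ref{block}}

Write the points of $\R^n$ as $(s,x)\in\R\times\R^m$, where $m=n-1\ge2$, and set $\varrho=|x|$ and $t=s/L$. The parameters are chosen in the order $\kappa$, $a$, $\eta$, $L$.

\medskip
\noindent\emph{Step 1: the ridge.} Let $G_0=\sqrt{1+\varrho^2}$, a cone with a rounded tip. Let $U(\varrho)$ be the first Dirichlet eigenfunction of the Euclidean unit ball of $\R^m$, with eigenvalue $\Lambda_0$, normalized by $\int_0^1U^2\varrho^{m-1}d\varrho=1$. Set
\[
E=(U')^2+\Lambda_0U^2,\qquad W=\varrho^{m-1}G_0'E .
\]
The equation for $U$ gives $E'=-2(m-1)(U')^2/\varrho$. Since $U(1)=0$,
\begin{equation}\label{sign}
W'(1)=U'(1)^2\big[G_0''(1)-(m-1)G_0'(1)\big]=2^{-3/2}\,U'(1)^2\,(3-2m)<0 .
\end{equation}
This is the only place where $n\ge3$ is used. Choose a smooth radial function $\xi\not\equiv0$, supported in an annulus $\{\varrho_0\le\varrho\le\varrho_1\}$ with $0<\varrho_0<\varrho_1<1$ on which $W'<0$. Put $\chi=\xi^2$.

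Let $\beta$ be smooth and even, equal to $t^2$ for $|t|\le9$ and to $0$ for $|t|\ge10$. Let $\Theta$ be smooth, even, convex and Lipschitz, with $\Theta=0$ for $|t|\le8$ and $\Theta''\ge1$ for $9\le|t|\le10$. Define
\[
G(t,x)=G_0(x)+\kappa\,\beta(t)\chi(x)+\Theta(t).
\]
We check that $G$ is convex for small $\kappa>0$. This is clear where $x\notin\supp\chi$ or $|t|>10$. In the remaining region $\partial_x^2G\ge c_0|dx|^2$ with $c_0>0$ independent of small $\kappa$, so it suffices to have $|\partial_xG_t|^2\le c_0G_{tt}$. For $|t|\le9$ this follows from $G_{tt}\ge2\kappa\xi^2$ and $|\partial_xG_t|^2\le C\kappa^2\xi^2$. For $9\le|t|\le10$ it follows from $G_{tt}\ge1/2$ and $|\partial_xG_t|\le C\kappa$. Fix such a $\kappa$, and set
\[
F(s,x)=a\big(G(s/L,x)-1\big).
\]
This function is convex and vanishes at the origin. For small $a>0$ it is $\alpha$-Lipschitz for every $L\ge1$.

\medskip
\noindent\emph{Step 2: the domain.} Let $\theta_0$ be smooth and even, with $\theta_0=0$ on $[-1,1]$, $\theta_0''>0$ elsewhere, and $\theta_0(2)\ge1$. For $0<\eta\le(1-\varrho_1^2)/128$ define
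\[
\phi=|x|^2+\theta(t),\qquad\theta(t)=\eta t^2+\theta_0(t).
\]
Then $\Omega=\{\phi<1\}$ is a Euclidean convex subset of $\{|s|<2L,\ |x|<1\}$. It contains the points $(\pm L,0)$ and the Euclidean ball of radius $1/2$ about the origin. Since $|dz|^2\le g_F\le2|dz|^2$, property (P1) holds for $L\ge9$.

The Hessian with respect to a graph metric is
\begin{equation}\label{hess}
\nabla^2\phi=\partial^2\phi-\frac{\langle\partial F,\partial\phi\rangle}{1+|\partial F|^2}\,\partial^2F .
\end{equation}
As quadratic forms in $(dt,dx)$, we have $\partial^2\phi=\theta''dt^2+2|dx|^2$ and $\partial^2F=a\,\partial^2_{(t,x)}G$. Moreover
\[
\langle\partial F,\partial\phi\rangle=a\big(L^{-2}G_t\theta'+2x\cdot\partial_xG\big).
\]
The points in (P2) satisfy $|t|\le6$ and $\phi\ge1$. There are two cases.

If $x\notin\supp\chi$, then $G=G_0$ near the point. We have $0\le x\cdot\partial G_0\le\varrho$ and $0\le\partial^2G_0\le|dx|^2/G_0$. Hence $\nabla^2\phi\ge2\eta\,dt^2+(2-2a^2)|dx|^2>0$.

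If $x\in\supp\chi$, then $\phi\ge1$ forces $\theta_0(t)\ge(1-\varrho_1^2)/2$. On this compact set of values of $t$, the function $\theta_0''$ has a positive lower bound. The last term in \eqref{hess} is at most $Ca^2(dt^2+|dx|^2)$ in absolute value, with $C$ independent of $\eta$ and $L$. So $\nabla^2\phi>0$ for small $a$, and (P2) is proved.

\medskip
\noindent\emph{Step 3: the cross-sections.} For $|t|\le2$, equip the unit ball of $\R^m$ with the metric
\[
h_t=|dx|^2+a^2(d_xG)^2=A^2d\varrho^2+\varrho^2g_{\Sp^{m-1}},\qquad A^2=1+a^2\big(G_0'+\kappa t^2\chi'\big)^2 .
\]
Let $\Lambda(t)$ be its first Dirichlet eigenvalue. The eigenfunction is radial, so $\Lambda(t)$ is the minimum of
\[
\frac{\int_0^1(w')^2A^{-1}\varrho^{m-1}d\varrho}{\int_0^1w^2A\,\varrho^{m-1}d\varrho}
\]
over nonzero functions with $w(1)=0$. First order perturbation of a simple eigenvalue gives
\[
\Lambda(t)=\Lambda_0-\frac{a^2}2\int_0^1\big(G_0'+\kappa t^2\chi'\big)^2E\,\varrho^{m-1}d\varrho+O(a^4).
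\]
Discarding the nonpositive term in $\kappa^2$ and integrating by parts, we obtain
\[
\Lambda(1)-\Lambda(0)\le-a^2\kappa\int_0^1\chi'W\,d\varrho+O(a^4)=a^2\kappa\int_0^1\chi W'\,d\varrho+O(a^4).
\]
The last integral is negative by the choice of $\chi$. Fix $a$ so small that the conclusions of Steps 1 and 2 hold and
\[
5\delta:=\Lambda(0)-\Lambda(1)>0 .
\]
By continuity there is $t_1\in(0,1)$ such that $\Lambda(t)\ge\Lambda(1)+4\delta$ for $|t|\le t_1$. Choose a smooth function $w$, compactly supported in the unit ball, whose Rayleigh quotient for $h_1$ is less than $\Lambda(1)+\delta$. Now fix $\eta$ as in Step 2, so small that $|x|^2<1-\eta$ on $\supp w$.

\medskip
\noindent\emph{Step 4: the double well.} On $\Omega$, the ratio of $g_F$ to $ds^2+h_{s/L}$ is $1+O(1/L)$. Consider the function $w(x)\sin\big(\pi(L-s)/\sqrt L\big)$ on $L-\sqrt L\le s\le L$, extended by zero. It is supported in $\Omega$, and its Rayleigh quotient tends to that of $w$ for $h_1$ as $L\to\infty$. Hence $\lambda_1\le\Lambda(1)+2\delta$ for large $L$.

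On the other hand, every cross-section of $\Omega$ lies in the unit ball. Integrating over the cross-sections, for large $L$ we get
\[
\int|\nabla\psi|^2\ge\big(\Lambda(1)+3\delta\big)\int\psi^2\ge(\lambda_1+\delta)\int\psi^2
\]
for all Lipschitz $\psi$ that vanish on $\partial\Omega$ and for $|s|\ge t_1L$.

We now use Agmon's argument \cite{Agmon}. Take $\psi=\omega u$, where
\[
\omega(s)=\big(e^{\nu(t_1L-|s|)}-1\big)_+,\qquad\nu^2=\delta/4 .
\]
Since $|\nabla s|\le1$, identity \eqref{picone} gives
\[
\delta\int\omega^2u^2\le\int(\omega')^2u^2\le\nu^2\int(\omega+1)^2u^2\le\frac\delta2\int\omega^2u^2+\frac\delta2 .
\]
Thus $\int\omega^2u^2\le1$, and so $\int_{\{|s|\le1\}}u^2\le Ce^{-2\nu t_1L}$.

The reflection $s\mapsto-s$ is an isometry of $\Omega$, so $u$ is even in $s$. Let $f=\max(-1,\min(s,1))$. Then $fu$ is odd, hence orthogonal to $u$. By \eqref{picone},
\[
\Gamma\le\frac{\int u^2|\nabla f|^2}{\int u^2f^2}\le\frac{\int_{\{|s|\le1\}}u^2}{1-\int_{\{|s|\le1\}}u^2}\le e^{-\nu t_1L}
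\]
for large $L$. This is (P3). \qed

\subsection{Sharp points on surfaces: proof of Theorem \ref{sharp}}

(i) For small $\eta>0$ consider the convex polyhedron
\[
Q_\eta=\big\{(s,y,z)\in\R^3:\ 0\le y\le11,\ |s|\le1+\eta y,\ |z|\le\eta y\big\}.
\]
As $\eta\to0$, its boundary collapses to a doubled rectangle, and the two vertices $(\pm1,0,0)$ become conical points of angle $\pi$. At every boundary point with $y\le10$, all outer normals have negative $y$-component.

Let $S$ be a smooth closed convex surface with $K>0$ that bounds a body Hausdorff close to $Q_\eta$. Normal cones are upper semicontinuous, so the outer normal $\nu$ of $S$ also has negative $y$-component on $\{y\le10\}$. There the Hessian $\nabla^2y=-\langle\nu,e_y\rangle\,\mathrm{II}$ is positive definite. Fix $h\in(0,1)$ and let $\Omega=S\cap\{y<h\}$.

Below, $o(1)$ refers to letting first $S\to\partial Q_\eta$ and then $\eta\to0$. In the first limit, the intrinsic distances converge uniformly \cite[Section 10.2]{BBI} and the area measures converge weakly \cite[Section 4.2]{Schneider}.

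On $\partial Q_\eta$, every point with $y\le h$ is joined to the level $y=h+\eta$, and also to the bottom edge, by paths of length $h+O(\eta)$ at most. So any two points of $\Omega$ are at distance at most $2+2h+o(1)$ in $S$. Minimizing geodesics between them stay in $\{y\le10\}$, where $y$ is strictly convex. Hence $\Omega$ is geodesically convex, and
\[
D\le2+2h+o(1),\qquad r\le h+o(1),\qquad\lambda_1\ge\frac{\pi^2}{4h^2}-o(1),
\]
the last inequality by \eqref{hersch}.

The area measure of $\Omega$ converges to $2\,ds\,dy$ on $[-1,1]\times[0,h]\times\{0\}$. Use the two test functions
\[
\cos\frac{\pi y}{2h}\qquad\text{and}\qquad\sin\frac{\pi s}2\,\cos\frac{\pi y}{2h}.
\]
Tangential gradients are bounded by ambient ones. On the limiting rectangle the two functions are orthogonal, and so are their gradients. The min-max principle gives $\lambda_2\le\pi^2/(4h^2)+\pi^2/4+o(1)$. Therefore
\[
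\Gamma D^2\le\pi^2(1+h)^2+o(1).
\]
Take $h$ small, and rescale the metric so that $K\ge1$.

\medskip

(ii) Let $u_0$ be the first eigenfunction of $\Omega$ for the round metric. Its only critical point is the centre. Choose finitely many disjoint discs $V_i\Subset\Omega$, with centres $x_i$ at which $\nabla u_0\ne0$, such that every ball of radius $\eps$ in $\Omega$ contains one of them.

For each integer $k\ge2$, apply Lemma \ref{graft} in every $V_i$, with tolerance $1/k$ and with the spike
\[
F(z)=\alpha_k\big(\sqrt{1+|z|^2}-1\big).
\]
By the Gauss--Bonnet theorem, the holonomy around the circle $\{|z|=\tau\}$ in the chart at $x_i$ is a rotation by the total curvature $\vartheta$ of the enclosed disc. As $\tau\to0$, the length of this circle tends to $0$. At the same time $\vartheta$ tends to the total curvature of $g_F$ on the unit disc, which lies in $(0,2\pi)$. Choose $\tau$ so small that each of these circles has length at most $k^{-1}\sin(\vartheta/2)$. Call the resulting metric $g_k$ and its first eigenfunction $u_k$.

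The metrics $g_k$ converge uniformly to the round one, and $K\ge(1-1/k)^2$. For large $k$ the domain has diameter less than $\pi$. A great circle that leaves $\Om$ travels a length greater than $\pi$ before it returns. So $\Omega$ is geodesically convex for $g_k$. Moreover $u_k\to u_0$ in $L^2$, and locally uniformly by \eqref{cy}.

Suppose that no $g_k$ with $k$ large satisfies the conclusion. Then, for some fixed $i$ and along a subsequence, $\nabla^2\log u_k\le\eps^{-1}g_k$ on $V_i$. By \eqref{cy},
\[
\Delta\log u_k=-\lambda_1-|\nabla\log u_k|^2\ge-C\qquad\text{on }V_i .
\]
Hence $|\nabla^2\log u_k|\le C$ on $V_i$, with $C$ independent of $k$.

Let $z_k$ be a point of the circle around $x_i$. Parallel transport of $\nabla\log u_k(z_k)$ around the circle gives
\[
2\sin(\vartheta/2)\,|\nabla\log u_k(z_k)|\le Ck^{-1}\sin(\vartheta/2).
\]
So $|\nabla\log u_k(z_k)|\to0$, and $z_k\to x_i$. The Hessian bound now gives, in the limit,
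\[
|\log u_0(x)-\log u_0(x_i)|\le C|xx_i|^2
\]
for $x$ near $x_i$. This contradicts $\nabla u_0(x_i)\ne0$. \qed

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Mathematical Notes 29, Princeton University Press, 1982.

\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. \textbf{24} (2011), 899--916.

\bibitem{AL} S. Aryan and M. B. Law, \emph{Concavity for elliptic and parabolic equations in locally symmetric spaces with nonnegative curvature}, preprint, 2025.

\bibitem{vdB} M. van den Berg, \emph{On condensation in the free-boson gas and the spectrum of the Laplacian}, J. Statist. Phys. \textbf{31} (1983), 623--637.

\bibitem{BCNSWW} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler, \emph{The vanishing of the fundamental gap of convex domains in $\mathbb H^n$}, Ann. Henri Poincar\'e \textbf{23} (2022), 595--614.

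\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

\bibitem{BBI} D. Burago, Yu. Burago and S. Ivanov, \emph{A course in metric geometry}, Graduate Studies in Mathematics 33, American Mathematical Society, 2001.

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. (2) \textbf{96} (1972), 413--443.

\bibitem{Cheng} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric applications}, Math. Z. \textbf{143} (1975), 289--297.

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

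\bibitem{DSW} X. Dai, S. Seto and G. Wei, \emph{Fundamental gap estimate for convex domains on sphere, the case $n=2$}, Comm. Anal. Geom. \textbf{29} (2021).

\bibitem{DPNZ} G. De Philippis and J. N\'u\~nez-Zimbr\'on, \emph{The behavior of harmonic functions at singular points of $\mathsf{RCD}$ spaces}, arXiv:1909.05220.

\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. \textbf{145} (2000), no.~688.

\bibitem{HWZ} C. He, G. Wei and Q. S. Zhang, \emph{Fundamental gap of convex domains in the spheres}, Amer. J. Math. \textbf{142} (2020).

\bibitem{Hersch} J. Hersch, \emph{Sur la fr\'equence fondamentale d'une membrane vibrante: \'evaluations par d\'efaut et principe de maximum}, Z. Angew. Math. Phys. \textbf{11} (1960), 387--413.

\bibitem{HMRV} S. Honda, L. Mari, M. Rimoldi and G. Veronelli, \emph{Density and non-density of $C^\infty_c\hookrightarrow W^{k,p}$ on complete manifolds with curvature bounds}, Nonlinear Anal. \textbf{211} (2021), 112429.

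\bibitem{Jerison} D. Jerison, \emph{The diameter of the first nodal line of a convex domain}, Ann. of Math. (2) \textbf{141} (1995), 1--33.

\bibitem{Kasue} A. Kasue, \emph{On a lower bound for the first eigenvalue of the Laplace operator on a Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{17} (1984), 31--44.

\bibitem{KN} G. Khan and X. H. Nguyen, \emph{Negative curvature constricts the fundamental gap of convex domains}, Ann. Henri Poincar\'e \textbf{25} (2024).

\bibitem{KNTW} G. Khan, X. H. Nguyen, M. Tuerkoen and G. Wei, \emph{Log-concavity and fundamental gaps on surfaces of positive curvature}, preprint, 2022.

\bibitem{KT} G. Khan and M. Tuerkoen, \emph{Spectral gap estimates on conformally flat manifolds}, preprint, 2024.

\bibitem{KTW} G. Khan, M. Tuerkoen and G. Wei, \emph{Modulus of concavity and fundamental gap estimates on surfaces}, preprint, 2023.

\bibitem{MV} L. Marini and G. Veronelli, \emph{The $L^p$ Calder\'on--Zygmund inequality on non-compact manifolds of positive curvature}, arXiv:2011.13025.

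\bibitem{OSW} K. Oden, C.-J. Sung and J. Wang, \emph{Spectral gap estimates on compact manifolds}, Trans. Amer. Math. Soc. \textbf{351} (1999), 3533--3548.

\bibitem{OS} Y. Otsu and T. Shioya, \emph{The Riemannian structure of Alexandrov spaces}, J. Differential Geom. \textbf{39} (1994), 629--658.

\bibitem{Rajala} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations \textbf{44} (2012), 477--494.

\bibitem{Schneider} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second edition, Cambridge University Press, 2014.

\bibitem{SWW} S. Seto, L. Wang and G. Wei, \emph{Sharp fundamental gap estimate on convex domains of sphere}, J. Differential Geom. \textbf{112} (2019), 347--389.

\bibitem{SWYY} I. M. Singer, B. Wong, S.-T. Yau and S. S.-T. Yau, \emph{An estimate of the gap of the first two eigenvalues in the Schr\"odinger operator}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{12} (1985), 319--333.

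\bibitem{Sturm} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. \textbf{196} (2006), 133--177.

\bibitem{YZ} Q. Yu and J.-Q. Zhong, \emph{Lower bounds of the gap between the first and second eigenvalues of the Schr\"odinger operator}, Trans. Amer. Math. Soc. \textbf{294} (1986), 341--349.

\end{thebibliography}

\end{document}
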